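\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\allowdisplaybreaks
\newcommand{\WENO}{\ensuremath{\mathsf{WENO}}}
\newcommand{\CWENO}{\ensuremath{\mathsf{CWENO}}}
\newcommand{\CWENOZ}{\ensuremath{\mathsf{CWENOZ}}}
\newcommand{\Popt}{P_{\mathsf{opt}}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Bounded variation and entropy convergence of third order WENO and Central WENO schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\WENO\ and Central \WENO\ schemes are built to compute shocks, yet their analysis has been largely confined to smooth data. We consider the classical semidiscrete finite volume schemes of order three, with Jiang--Shu weights and $\epsilon$ proportional to the square of the mesh size, for a one-dimensional scalar conservation law with data of bounded variation. No limiter is added and no bound on the numerical solution is assumed. For every $C^2$ flux we prove that the total variation is bounded uniformly in the mesh size, that the maximum principle holds asymptotically, and that all shocks of the limit satisfy the Lax inequalities. The schemes converge to the entropy solution if the flux has at most one inflection point, and may fail to do so if it has two. The results extend to a nested \CWENO\ reconstruction of arbitrary order.

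{\bf MSC2020.} 65M08, 65M12, 35L65.
\end{abstract}

\section{Introduction}

This paper concerns the convergence of high order finite volume schemes to discontinuous solutions of the conservation law
\begin{equation}\label{eq:law}
\partial_tu+\partial_xf(u)=0,\qquad u(0,\cdot)=u^0,
\end{equation}
where $x\in\T=\mathbb R/\mathbb Z$, $f\in C^2(\mathbb R)$ and $u^0\in BV(\T)$. We divide $\T$ into cells $\Omega_j$ of size $h$ centred at $x_j=jh$. The approximate cell averages $u_j(t)$ start from the cell averages of $u^0$ and solve
\begin{equation}\label{eq:scheme}
\dot u_j=-\frac1h\Big(F\big(u^-_{j+1/2},u^+_{j+1/2}\big)-F\big(u^-_{j-1/2},u^+_{j-1/2}\big)\Big).
\end{equation}
Here $F$ is a monotone numerical flux and the interface values $u^\pm_{j+1/2}$ come from a reconstruction procedure. We write $u_h$ for the function equal to $u_j$ on $\Omega_j$.

The Weighted Essentially Non-Oscillatory (\WENO) reconstruction of Jiang and Shu \cite{JS} and the Central \WENO\ (\CWENO) reconstruction of Levy, Puppo and Russo \cite{LPR} are standard choices. Their accuracy on smooth data is well understood and depends on a parameter $\epsilon$ in the nonlinear weights. Taking $\epsilon$ proportional to $h^2$ gives the full order also at critical points \cite{ABBM,Kolb,CS}. Cravero, Semplice and Visconti \cite{CSV} obtained the corresponding conditions for Z-type weights (\CWENOZ) in any dimension.

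Much less is known once shocks are present. Levy, Puppo and Russo \cite{LPRtv} gave numerical evidence that their staggered \CWENO\ schemes are total variation bounded (TVB), and proposed this as a first step towards a convergence proof. The experiments of \cite{CSV} indicate that the behaviour of the total variation depends on how $\epsilon$ scales with $h$. The lack of a convergence proof for non-smooth solutions is pointed out in \cite{CS}. To our knowledge, neither a TVB estimate nor convergence through shocks has been established for a classical \WENO\ scheme that retains its order at critical points.

The available theories apply to other schemes. Total variation diminishing (TVD) schemes \cite{Harten,Sweby} are compact, and several of them converge to the entropy solution for convex fluxes \cite{Yang}, but they lose accuracy at smooth extrema \cite{OC}. Shu's TVB correction \cite{Shu} suspends the limiter where the differences of the data are $O(h^2)$. With $\epsilon\sim h^2$, instead, the weights cease to limit on the much larger scale $h$, and a cell by cell estimate allows the total variation to grow at the rate $h^{-1}$. Energy or entropy stability can be obtained by redesigning the scheme \cite{YC,FR} or through the sign property of $\mathsf{ENO}$ \cite{FMT,LW}. Recently Wei and Shu \cite{WS} proved convergence of damped discontinuous Galerkin schemes for strictly convex fluxes, assuming a uniform bound. Basti and Camilli \cite{BC} proved it for semi-Lagrangian \CWENO\ schemes for Hamilton--Jacobi equations with $h=o(\Delta t)$. For nonconvex fluxes, \WENO\ schemes of order five and higher have been seen to approach wrong solutions \cite{KPP,QS,LR}, and Qiu and Shu \cite{QS} restore convergence by first order modifications.

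We prove that the classical \WENO3 and \CWENO3 schemes with $\epsilon=C_\epsilon h^2$ need no modification. For every flux they are TVB, their overshoots of the range of $u^0$ vanish as $h\to0$, and their limits contain only Lax shocks. Hence they converge to the entropy solution whenever $f$ has at most one inflection point on the range of the data. This covers the Burgers, cubic and Buckley--Leverett equations, and the restriction is sharp.

The proof replaces the total variation by $h\sum_jG\big((u_{j+1}-u_j)/h\big)$, where $G$ is strictly convex with linear growth. The Jiang--Shu weights differ from the linear ones at first order, and this difference is what makes the transport part of the scheme dissipate the functional. The choice of $G$ was guided by the entropy methods for fourth order parabolic equations, see \cite{JM}. A one-parameter family of such functionals also gives the entropy condition.

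In \S\ref{sec:analysis} we introduce a class of admissible weights and prove the convergence theorem for it. In \S\ref{sec:rec} we show that \WENO3 and \CWENO3 belong to this class and construct convergent schemes of any order. Conclusions are drawn in \S\ref{sec:concl}, and Appendix~\ref{sec:app} collects the computations for \CWENO3.

\section{Analysis of three-point \WENO\ schemes}\label{sec:analysis}

Dividing $u$ by $\sqrt{C_\epsilon}$ and rescaling $f$ and $F$ accordingly, we may assume $\epsilon=h^2$. We use the notation
\[
w_j=\frac{u_{j+1}-u_j}{h},\qquad \br{w}=\sqrt{1+w^2}.
\]
The letters $C$ and $\kappa$ denote positive constants independent of $h$, $j$, $t$ and of the parameter $\nu$ introduced in \S\ref{ssec:G}.

\subsection{Definitions and examples}

\begin{definition}\label{def:flux}
A \emph{regular monotone flux} is a locally Lipschitz function $F$, nondecreasing in its first argument and nonincreasing in its second, with $F(z,z)=f(z)$ and with the following property. There are locally Lipschitz functions $\alpha^\pm\ge0$ with $\alpha^+-\alpha^-=f'$ such that, on bounded sets, for every $z$ and almost every $y$,
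\begin{equation}\label{eq:F}
|\partial_yF(y,z)-\alpha^+(z)|+|\partial_yF(z,y)+\alpha^-(z)|\le C|y-z|.
\end{equation}
\end{definition}

\begin{example}\label{ex:flux}
The Godunov and Engquist--Osher fluxes are regular monotone with $\alpha^\pm=\max(\pm f',0)$. Indeed, they reduce to the upwind flux if $f'$ has no zero between $y$ and $z$, and otherwise each term in \eqref{eq:F} is $O(|y-z|)$. Direct differentiation gives the same conclusion for the local Lax--Friedrichs flux with viscosity equal to the maximum of $|f'|$ between $y$ and $z$.
\end{example}

As in \cite{SST}, we regard a three-point reconstruction as a function of two consecutive slopes $a,b$. We associate to them the quantities
\begin{equation}\label{eq:rsv}
r=\frac{\br b}{\br a},\qquad \sigma=1-\frac{1+ab}{\br a\br b}\in[0,2),\qquad v=1-\frac{1-\sigma}{r}=\frac{b(b-a)}{\br b^2},
\end{equation}
so that $(b-a)^2=\br a^2\big((r-1)^2+2r\sigma\big)$. Given a \emph{weight} $q=q(r,\sigma)$, we set $\phi(a,b)=b-\frac13q\,(b-a)$ and
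\begin{equation}\label{eq:rec}
u^-_{j+1/2}=u_j+\tfrac h2\phi(w_{j-1},w_j),\qquad u^+_{j-1/2}=u_j-\tfrac h2\phi(w_j,w_{j-1}).
\end{equation}

Let $P_1$, $P_2$ and $\Popt$ interpolate the cell averages on $\{j-1,j\}$, $\{j,j+1\}$ and $\{j-1,j,j+1\}$. Their values at $x_{j+1/2}$ correspond to $q=3$, $q=0$ and $q=1$. The Jiang--Shu indicators and nonlinear weights are
\[
I[P]=\sum_{i\ge1}h^{2i-1}\int_{\Omega_j}\big(P^{(i)}\big)^2\dd x,\qquad
\omega_k=\frac{d_k(I_k+\epsilon)^{-2}}{\sum_id_i(I_i+\epsilon)^{-2}}.
\]
With $(a,b)=(w_{j-1},w_j)$ we have $I_1=I[P_1]=h^2a^2$ and $I_2=I[P_2]=h^2b^2$.

\begin{example}[\WENO3]\label{ex:weno}
One evaluates $\omega_1P_1+\omega_2P_2$, with $(d_1,d_2)=(\frac13,\frac23)$ at $x_{j+1/2}$ and $(\frac23,\frac13)$ at $x_{j-1/2}$. This is \eqref{eq:rec} with
\[
q=q_W(r):=\frac{3r^4}{r^4+2}.
\]
\end{example}

\begin{example}[\CWENO3]\label{ex:cweno}
Let $\frac12\le d_0\le\frac34$, $d_1=d_2=\frac12(1-d_0)$ and $P_0=(\Popt-d_1P_1-d_2P_2)/d_0$. One evaluates $\omega_0P_0+\omega_1P_1+\omega_2P_2$, with either $I_0=I[\Popt]$ or $I_0=I[P_0]$. This includes the linear weights and indicators of \cite{LPR} and of \cite{CSV}. Put $n=d_0/d_1\in[2,6]$. Then $P_0$ corresponds to $q=1-1/n$, and $I_0=h^2\big(\frac12(a^2+b^2)+\beta(b-a)^2\big)$ with, respectively,
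\[
\beta=\tfrac56\qquad\text{or}\qquad\beta=\beta_n:=\tfrac{13}{12}\big(1+\tfrac2n\big)^2-\tfrac14\le\tfrac{49}{12}.
\]
We obtain \eqref{eq:rec} with
\begin{equation}\label{eq:qC}
q=\frac{3+(n-1)\mu}{1+r^{-4}+n\mu},\qquad \mu=\Gamma^{-2},\qquad
\Gamma=r+\big(\beta+\tfrac12\big)(r-1)^2+2\beta r\sigma.
\end{equation}
\end{example}

To state our condition on the weight, we define, for $s>-1$ and $qv>-1$,
\begin{gather*}
\lambda(s)=\int_0^1\frac{1-y}{(1+sy)^2}\dd y=\frac{s-\log(1+s)}{s^2},\\
K(q,r,v)=5\lambda(1/r-1)-(3-q)r-q^2\lambda(qv).
\end{gather*}

\begin{definition}\label{def:adm}
A smooth function $q$ on $(0,\infty)\times[0,2]$ is an \emph{admissible weight} if, with $v=1-(1-\sigma)/r$,
\begin{itemize}
\item[(A1)] $q(1,0)=1$, $\;0\le q\le Cr^2\;$ and $\;0\le3-q\le Cr^{-2}$;
\item[(A2)] $3-q<5/(1+r)\;$ and $\;1+qv>0$;
\item[(A3)] on each compact set, $K(q,r,v)\ge\kappa\big((r-1)^2+\sigma\big)$ for some $\kappa>0$.
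\end{itemize}
\end{definition}

\begin{remark}\label{rem:acc}
On smooth data $b-a=O(h)$ and thus $q=1+O(h)$. The values \eqref{eq:rec} then differ from those of $\Popt$ by $O(h^3)$, whether or not a critical point is present.
\end{remark}

\subsection{Properties of the regularized total variation}\label{ssec:G}

Let $q$ be admissible. For $0<\nu\le\frac12$ we define $G$ and $H$ by
\[
G''(w)=\br w^{-2-\nu},\quad G'(0)=0,\quad G(0)=\frac1\nu,\qquad
H(w)=wG'(w)-G(w)=-\frac1\nu\br w^{-\nu}.
\]
Then
\begin{equation}\label{eq:G}
|G'|\le\frac\pi2,\qquad \kappa\br w\le G(w)\le\frac\pi2|w|+\frac1\nu,\qquad |\nu G(w)-1|+|\nu H(w)+1|\le C\nu\br w.
\end{equation}
Let $D(y,z)=G(y)-G(z)-G'(z)(y-z)\ge0$ be the Bregman divergence of $G$. For a pair $(a,b)$ with weight $q$ we put $b^*=b+q(b-a)$ and
\begin{align*}
Q(a,b)&=H(b)-\tfrac16D(b^*,b),\\
\D(a,b)&=5D(a,b)-(3-q)(b-a)\big(G'(b)-G'(a)\big)-D(b^*,b).
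\end{align*}
These will play the roles of a flux and of a dissipation. Finally, the difference of two consecutive interface values, divided by $h$, has the form
\[
W(a,b,c)=b+\tfrac12\big(\phi(b,c)-\phi(a,b)\big).
\]

\begin{proposition}\label{prop:id}
For all $a,b,c\in\mathbb R$,
\begin{equation}\label{eq:id}
W(a,b,c)\big(G'(c)-G'(b)\big)=Q(b,c)-Q(a,b)-\tfrac16D(b^*,c)-\tfrac16\D(b,c).
\end{equation}
\end{proposition}

\begin{proof}
Let $Y=G'(c)-G'(b)$ and let $\tilde q$ be the weight of the pair $(b,c)$. Then $6W=6b+(3-\tilde q)(c-b)+(b^*-b)$. Multiply by $Y$ and insert
\[
bY=H(c)-H(b)-D(b,c),\qquad (b^*-b)Y=D(b^*,b)+D(b,c)-D(b^*,c),
\]
which follow from the definitions of $H$ and $D$.
\end{proof}

We will also need the quadratic polynomial
\[
p(x)=\frac{\br{a+x(b-a)}^2}{\br a^2}=(1-x)^2+2r(1-\sigma)x(1-x)+r^2x^2,
\]
which satisfies
\begin{equation}\label{eq:pout}
p(1+y)=r^2(1+vy)^2+\sigma(2-\sigma)y^2\ge r^2(1+vy)^2.
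\end{equation}

\begin{lemma}\label{lem:bounds}
We have $1+qv\ge\kappa$ and
\begin{equation}\label{eq:bounds}
|\phi(a,b)|\le C\min\{\br a,\br b\},\qquad |W(a,b,c)|\le C\br b,\qquad |Q(a,b)-H(b)|\le C\br b^{-\nu}.
\end{equation}
Moreover, there is $\Lambda_0\ge4$, independent of $\nu$, such that $\br b\ge\Lambda_0\br c$ implies
\begin{equation}\label{eq:corner}
W(a,b,c)\operatorname{sgn}b\ge\tfrac14\br b,\qquad \big(G'(b)-G'(c)\big)\operatorname{sgn}b\ge\kappa\br c^{-1-\nu}.
\end{equation}
\end{lemma}

\begin{proof}
We have $v\ge0$ for $r\ge1$, and $qv\ge-Cr$ by (A1). On the remaining compact set, $1+qv\ge\kappa$ follows from (A2).

By (A1), $q|b-a|\le C\br b$ and $(3-q)|b-a|\le C\br a$. Since $\phi=b-\frac13q(b-a)=a+\frac13(3-q)(b-a)$, the bounds on $\phi$ and $W$ follow. By Taylor's formula and \eqref{eq:pout},
\[
D(b^*,b)=(b-a)^2\int_0^q(q-y)\br{b+y(b-a)}^{-2-\nu}\dd y\le Cq^2(b-a)^2\br b^{-2-\nu}\le C\br b^{-\nu}.
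\]
Next, $b\,\phi(a,b)=b^2-\frac13qv\br b^2\le b^2+\frac13\br b^2$. Hence $bW\ge\frac12b^2-\frac16\br b^2-C\br b\br c$, which gives the first part of \eqref{eq:corner}. For the second part, integrate $G''$ over $[\br c,2\br c]\subset[|c|,|b|]$.
\end{proof}

\begin{proposition}\label{prop:pos}
There is $\nu_0\in(0,\frac12]$ such that $\D(a,b)>0$ whenever $a\ne b$ and $0<\nu\le\nu_0$.
\end{proposition}

\begin{proof}
Taylor's formula gives $\D(a,b)=(b-a)^2\br a^{-2-\nu}J_\nu(r,\sigma)$, where
\begin{equation}\label{eq:J}
J_\nu=\int_0^1\frac{5x-3+q}{p(x)^{1+\nu/2}}\dd x-\int_0^q\frac{q-y}{p(1+y)^{1+\nu/2}}\dd y.
\end{equation}
We show that $J_\nu>0$ for all $(r,\sigma)\ne(1,0)$ if $\nu$ is small.

\emph{Step 1: $r^2J_0\ge K(q,r,v)$ for $\sigma<2$.} By \eqref{eq:pout}, the second integral is at most $r^{-2}q^2\lambda(qv)$. In the first one we substitute $x=\xi/(\xi+r)$ and map $\xi>1$ onto $(0,1)$ by $\xi\mapsto1/\xi$. It becomes
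\begin{equation}\label{eq:fold}
\frac2r\int_0^1\frac{\Theta(\xi)\dd\xi}{(1+\xi)^2-2\sigma\xi},\qquad
\Theta(\xi)=q-3+\frac52\Big(\frac{\xi}{\xi+r}+\frac1{1+r\xi}\Big).
\end{equation}
If we replace $\sigma$ by $0$ in the denominator, keeping $q$ fixed, \eqref{eq:fold} equals $r^{-2}\big(5\lambda(1/r-1)-(3-q)r\big)$, which is nonnegative by (A3). It remains to see that this replacement does not increase \eqref{eq:fold}.

The derivative $\Theta'$ has the sign of $1-r$. If $r\ge1$, then $\Theta\ge\Theta(1)>0$ by (A2) and the claim is clear. If $r<1$, both $\Theta$ and $(1+\xi)^2/\big((1+\xi)^2-2\sigma\xi\big)\ge1$ are nondecreasing, and the claim follows from Chebyshev's integral inequality for the measure $(1+\xi)^{-2}\dd\xi$.

\emph{Step 2: a neighbourhood of $(1,0)$.} There $J_\nu$ is smooth in $(\nu,r,\sigma)$. For $p\equiv1$, \eqref{eq:J} equals $-\frac12(q-1)^2$, and moreover
\[
\int_0^1(5x-2)x\dd x=\int_0^1(1-y)(1+y)\dd y.
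\]
Hence $J_\nu(1,0)=\partial_rJ_\nu(1,0)=0$ for every $\nu$, and $|J_\nu-J_0|\le C\nu\big((r-1)^2+\sigma\big)$. By Step 1 and (A3), $J_\nu>0$ in a fixed punctured neighbourhood of $(1,0)$ for small $\nu$.

\emph{Step 3: large and small $r$.} By \eqref{eq:pout} and Lemma~\ref{lem:bounds}, the second integral in \eqref{eq:J} is at most $Cq^2r^{-2-\nu}$. On $[0,1]$ we have $|\sqrt{p(x)}-(1-x)|\le rx$.

For large $r$, the first integrand can be negative only for $x\le Cr^{-2}$, and this part contributes at least $-Cr^{-4}$. The interval $[1/r,1]$ contributes at least $\kappa r^{-2-\nu}\log r$. For small $r$, the integrand can be negative only for $x\le\frac35$, which contributes at least $-C$. The interval $[1-r,1]$ contributes at least $\kappa r^{-1-\nu}$, while $q^2r^{-2-\nu}\le C$. In both cases $J_\nu>0$ for all $\sigma$ and $\nu$.

\emph{Step 4: the remaining compact set.} For $\sigma=2$, the only zero of $p$ is $x=1/(1+r)$, where $5x-3+q>0$ by (A2). Thus $J_0=+\infty$ for $\sigma=2$, and by Fatou's lemma $J_\nu$ is lower semicontinuous in $(\nu,r,\sigma)$ up to $\sigma=2$. Since $J_0>0$ on the compact set, so is $J_\nu$ for small $\nu$.
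\end{proof}

\begin{remark}
For $f(u)=u$ and the upwind flux, summing \eqref{eq:id} over the grid shows that $h\sum_jG(w_j)$ is nonincreasing for all $h$ and all times.
\end{remark}

\subsection{Convergence of the scheme}

Let $u_{\min}$ and $u_{\max}$ be the essential infimum and supremum of $u^0$. We allow a small perturbation of the interface values, which will be used only in \S\ref{ssec:high}.

\begin{theorem}\label{th:main}
Let $f\in C^2(\mathbb R)$, $u^0\in BV(\T)$ and $T>0$. Let $F$ be a regular monotone flux and $q$ an admissible weight. Assume that the interface values in \eqref{eq:scheme} are given by \eqref{eq:rec}, or are locally Lipschitz functions of the cell averages that differ from \eqref{eq:rec} by at most $Ch^{5/2}$. Then, for all sufficiently small $h$, the solution of \eqref{eq:scheme} exists on $[0,T]$ and the following hold.
\begin{itemize}
\item[(i)] $\sup_{t\le T}\mathrm{TV}(u_h(t))$ is bounded independently of $h$.
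\item[(ii)] $u_{\min}-o(1)\le u_h\le u_{\max}+o(1)$ as $h\to0$, uniformly on $[0,T]\times\T$.
\item[(iii)] Every sequence $h\to0$ has a subsequence along which $u_h$ converges in $C([0,T];L^1(\T))$. Every such limit is a weak solution $u\in BV((0,T)\times\T)$ of \eqref{eq:law}. At $\mathcal H^1$-almost every point of its jump set, the left and right states and the speed $s$ satisfy
\begin{equation}\label{eq:lax}
f'(u_L)\ge s\ge f'(u_R).
\end{equation}
\item[(iv)] Suppose that $f$ has at most one inflection point, in the sense that $[u_{\min},u_{\max}]$ is the union of two intervals on each of which $f'$ is monotone. Then $u_h$ converges in $C([0,T];L^1(\T))$ to the entropy solution of \eqref{eq:law}.
\end{itemize}
\end{theorem}

Let $T_h\le T$ be the largest time up to which all $u_j$ stay in $[u_{\min}-1,u_{\max}+1]$. We work on $[0,T_h]$, where $h\br{w_j}\le C$ and the interface values are bounded. The proof of (ii) will show that $T_h=T$.

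To each cell $j$ and each sign we associate a triple of slopes:
\[
(a,b,c)=(w_{j-2},w_{j-1},w_j)\ \text{ for }+,\qquad (a,b,c)=(w_{j+1},w_j,w_{j-1})\ \text{ for }-.
\]
We set $W_j^\pm=W(a,b,c)$, $\D_j^\pm=\D(b,c)$, $Q^\pm_j=Q(w_{j\mp1},w_j)$ and
\begin{align*}
Y_j^\pm&=G'(c)-G'(b)=\pm\big(G'(w_j)-G'(w_{j-1})\big),\\
\Delta_j^\pm&=Q(b,c)-Q(a,b)=\pm\big(Q_j^\pm-Q_{j-1}^\pm\big).
\end{align*}
For $\nu\le\nu_0$, Propositions~\ref{prop:id} and~\ref{prop:pos} give
\begin{equation}\label{eq:key}
W_j^\pm Y_j^\pm\le\Delta_j^\pm-\tfrac16\D_j^\pm\le\Delta_j^\pm.
\end{equation}

From now on $u^\pm_{j+1/2}$ denote the values \eqref{eq:rec}, so that $hW_j^\pm=u^\mp_{j+1/2}-u^\mp_{j-1/2}$. Adding and subtracting $F(u^-_{j+1/2},u^+_{j-1/2})$ in \eqref{eq:scheme} yields the incremental form
\begin{equation}\label{eq:incr}
\dot u_j=-A_j^+W_j^++A_j^-W_j^-+O(h^{3/2}).
\end{equation}
Here $A_j^+\ge0$ is the difference quotient of $F(\cdot,u^+_{j-1/2})$ between $u^-_{j-1/2}$ and $u^-_{j+1/2}$, and $A_j^-\ge0$ is that of $-F(u^-_{j+1/2},\cdot)$ between $u^+_{j-1/2}$ and $u^+_{j+1/2}$. If $W_j^\pm=0$, we put $A_j^\pm=\alpha^\pm(u_j)$. By \eqref{eq:bounds}, all the states involved lie within $Ch\br b$ of $u_j$, so \eqref{eq:F} gives
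\begin{equation}\label{eq:A}
|A_j^\pm-\alpha^\pm(u_j)|\le Ch\br b.
\end{equation}

\begin{proof}[Proof of (i) on $\lbrack0,T_h\rbrack$]
Take $\nu=\nu_0$. By \eqref{eq:incr} and \eqref{eq:key},
\[
\frac{\mathrm d}{\mathrm dt}\,h\sum_jG(w_j)=-\sum_j\dot u_jY_j^+\le\sum_{j,\pm}A_j^\pm\big(\Delta_j^\pm-\tfrac16\D_j^\pm\big)+Ch^{1/2}.
\]
Since $Q$ is bounded, summation by parts, \eqref{eq:A} and \eqref{eq:G} give
\[
\sum_jA_j^\pm\Delta_j^\pm\le C\sum_j|A^\pm_{j+1}-A^\pm_j|\le Ch\sum_j\br{w_j}\le Ch\sum_jG(w_j).
\]
Initially $h\sum_jG(w_j)\le C(1+\mathrm{TV}(u^0))$. Gronwall's lemma and \eqref{eq:incr} then yield
\begin{equation}\label{eq:BV}
\sup_{t\le T_h}h\sum_j\big(\br{w_j}+|\dot u_j|\big)+\int_0^{T_h}\sum_{j,\pm}A_j^\pm\D_j^\pm\dd t\le C,
\end{equation}
where $\D$ is computed with $\nu=\nu_0$.
\end{proof}

For the other statements we localize this estimate in $(t,x)$ and in $u$. Let $\chi\in C^2(\mathbb R)$ be strictly positive and let $\varphi(t,x)\ge0$ be smooth. Constants may now depend on $\chi$. We write $\varphi_j=\varphi(t,x_j)$, $\chi_j=\chi(u_j)$, $H_j=H(w_j)$, $\psi_j^\pm=\chi_j\alpha^\pm(u_j)$, and we define
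\begin{gather*}
\bar\chi_j=\int_0^1\chi(u_j+yhw_j)\dd y,\qquad \E=h\sum_j\varphi_j\bar\chi_jG(w_j),\\
Z_j=H_j\int_0^1(1-y)\chi'(u_j+yhw_j)\dd y+H_{j-1}\int_0^1y\,\chi'(u_{j-1}+yhw_{j-1})\dd y,\\
R_j^\pm=A_j^\pm W_j^\pm\big(\chi_jY_j^\pm\pm hZ_j\big)-\psi_j^\pm\Delta_j^\pm,\qquad
E_j=\frac1h\sum_\pm\Big(R_j^\pm\mp Q_j^\pm\big(\psi^\pm_{j+1}-\psi_j^\pm\big)\Big).
\end{gather*}
The point of the next lemma is that the source $E_j$ is sublinear in the slopes, and therefore cannot concentrate on shocks.

\begin{lemma}\label{lem:local}
For $h\le\nu\le\nu_0$,
\begin{equation}\label{eq:local}
\begin{aligned}
\dot\E\le{}& h\sum_j\Big(\bar\chi_jG(w_j)\,\partial_t\varphi_j-H_j\,\chi_{j+1}f'(u_{j+1})\frac{\varphi_{j+1}-\varphi_j}h+\varphi_jE_j\Big)\\
&+C\|\partial_x\varphi\|_\infty+Ch^{1/2}\|\varphi\|_\infty,
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:E}
E_j\le\frac C\nu\big(\br{w_{j-1}}^{1-\nu}+\br{w_j}^{1-\nu}\big).
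\end{equation}
\end{lemma}

\begin{proof}
Since $h\bar\chi_jw_j=\int_{u_j}^{u_{j+1}}\chi$ and $G=wG'-H$,
\[
h\frac{\mathrm d}{\mathrm dt}\big(\bar\chi_jG(w_j)\big)=G'(w_j)\big(\chi_{j+1}\dot u_{j+1}-\chi_j\dot u_j\big)-hH_j\frac{\mathrm d\bar\chi_j}{\mathrm dt}.
\]
We multiply by $\varphi_j$, sum, and collect the coefficient of $\dot u_j$. Replacing $\varphi_{j-1}$ by $\varphi_j$ in this coefficient costs at most $C\|\partial_x\varphi\|_\infty$, by \eqref{eq:BV} and $h|H|\le1$. By \eqref{eq:incr}, what remains is
\[
-\sum_j\varphi_j\dot u_j\big(\chi_jY_j^++hZ_j\big)=\sum_{j,\pm}\varphi_j\big(R_j^\pm+\psi_j^\pm\Delta_j^\pm\big)+O(h^{1/2}\|\varphi\|_\infty).
\]
Summation by parts gives
\[
\sum_j\varphi_j\psi_j^\pm\Delta_j^\pm=\mp\sum_jQ_j^\pm\Big(\varphi_j(\psi^\pm_{j+1}-\psi^\pm_j)+\psi^\pm_{j+1}(\varphi_{j+1}-\varphi_j)\Big).
\]
Using $|Q_j^\pm-H_j|\le C$ and $\alpha^+-\alpha^-=f'$ in the last term, we obtain \eqref{eq:local}.

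We turn to \eqref{eq:E}. Clearly $|Q_j^\pm(\psi^\pm_{j+1}-\psi^\pm_j)|\le C\nu^{-1}h\br{w_j}^{1-\nu}$. Dropping the indices, it suffices to prove
\begin{equation}\label{eq:R}
R\le C\nu^{-1}h\br b^{1-\nu}.
\end{equation}
By \eqref{eq:bounds}, $|\Delta|+|Z|\le C\nu^{-1}(\br b^{-\nu}+\br c^{-\nu})$. Let $\Lambda=C_1/\nu$, with $C_1\ge\Lambda_0$ to be chosen independently of $\nu$. Note that $\Lambda^\nu$ is bounded uniformly in $\nu$.

If $\br b\le\Lambda\br c$, then $|\Delta|+|Z|\le C\nu^{-1}\br b^{-\nu}$. By \eqref{eq:key}, \eqref{eq:A} and \eqref{eq:bounds},
\begin{equation}\label{eq:Rsmooth}
R\le\chi_j(A-\alpha)\Delta\pm hAWZ\le Ch\br b\big(|\Delta|+|Z|\big),
\end{equation}
where $\alpha=\alpha^\pm(u_j)$. This proves \eqref{eq:R} in this case.

If $\br b>\Lambda\br c$, put $L=\frac14\Lambda\br c$. By \eqref{eq:corner}, we have $WY<0$, $\br c\le L\le|W|$ and
\[
|\Delta|+|Z|\le C\nu^{-1}\br c^{-\nu}\le\frac{C}{C_1}L|Y|,
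\]
with $C$ independent of $C_1$. As $hL\le h\br b$ is bounded, we can fix $C_1$ so large that $h|Z|\le\frac12\chi_j|Y|$ and $|\Delta|\le\frac12L|Y|$. Then
\[
R\le-\tfrac12\chi_jA|W||Y|+\chi_j\alpha|\Delta|\le\chi_j|\Delta|\big(\alpha-A|W|/L\big).
\]
Now $hA|W|$ is the variation of $F$ along a segment of length $h|W|$ that is parallel to an axis and starts at $(u^-_{j+1/2},u^+_{j-1/2})$. By \eqref{eq:bounds}, both coordinates of this point lie within $Ch\br c$ of $u_j$. Since $F$ is monotone, its variation is at least that on the initial part of length $hL$. Hence \eqref{eq:F} gives $A|W|\ge L(\alpha-ChL)$, and
\[
R\le ChL|\Delta|\le C\nu^{-1}h\Lambda\br c^{1-\nu}\le C\nu^{-1}h\Lambda^\nu\br b^{1-\nu}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (ii)]
Take $\nu=\nu_0$ and $\varphi\equiv1$. We claim that, uniformly for $t\le T_h$,
\begin{equation}\label{eq:gron}
\E(t)\le\E(0)+C_0\int_0^t\E\dd t'+o(1)\qquad\text{as }h\to0,
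\end{equation}
where $C_0$ denotes constants that do not depend on $\chi$.

Fix $B>1$ and call $j$ \emph{good} if $|w_i|\le B$ for $|i-j|\le2$. By \eqref{eq:BV}, the other cells have total length at most $C/B$. By \eqref{eq:E} and H\"older's inequality, they contribute at most $CB^{-\nu_0}$ to $h\sum_jE_j$.

For good $j$, we use the first inequality in \eqref{eq:Rsmooth}, which always holds, together with \eqref{eq:A} and a Taylor expansion of $\chi$. This gives
\begin{align*}
E_j\le{}& C_0\big(\bar\chi_{j-1}G(w_{j-1})+\bar\chi_jG(w_j)\big)\\
&+\sum_\pm\pm\,\alpha^\pm(u_j)\chi'(u_j)\Big[\tfrac12(H_{j-1}+H_j)W_j^\pm-w_jQ_j^\pm\Big]+C_Bh,
\end{align*}
with $C_0$ independent of $B$. The square bracket is a smooth function of $w_{j-2},\dots,w_{j+1}$ that vanishes when these slopes coincide. By \eqref{eq:A}, the second line is thus at most
\[
C_B\Big(h+\sum_\pm\sum_{|i-j|\le1}A_i^\pm|w_i-w_{i-1}|\Big).
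\]
By Proposition~\ref{prop:pos} and compactness, $|w_i-w_{i-1}|\le\delta+C_{B,\delta}\D_i^\pm$ for every $\delta>0$. In view of \eqref{eq:BV}, the second line contributes at most $C_B\delta+C_{B,\delta}h$ to $\int h\sum_jE_j\dd t$. Letting $h\to0$, then $\delta\to0$ and then $B\to\infty$, we deduce \eqref{eq:gron} from \eqref{eq:local}.

Now let $\chi=\eta+\chi_*$, where $\eta>0$ and $\chi_*\ge0$ is smooth and vanishes exactly on $[u_{\min},u_{\max}]$. Then $\E(0)\le C_0\eta$, while
\[
\E(t)\ge\kappa\int_{\min_ju_j}^{\max_ju_j}\chi_*(z)\dd z.
\]
By \eqref{eq:gron} and Gronwall's lemma, and since $\eta$ is arbitrary, this integral tends to zero uniformly on $[0,T_h]$. The scheme is conservative, so the interval of integration contains the mean of $u^0$. This proves (ii) on $[0,T_h]$. In particular $T_h=T$ for small $h$, which completes the proof of (i) as well.
\end{proof}

\begin{proof}[Proof of (iii)]
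By \eqref{eq:BV} and the theorems of Helly and Arzel\`a--Ascoli, $u_h$ is relatively compact in $C([0,T];L^1(\T))$ and each limit $u$ is in $BV$. The numerical flux at $x_{j+1/2}$ differs from $f(u_j)$ by at most $Ch\br{w_j}$, so $u$ is a weak solution of \eqref{eq:law}.

Let $w_h=w_j$ on $\Omega_j$. Along a subsequence, $\br{w_h}$ converges weakly-$*$ to a finite measure $\mathfrak m$. Let $g\in L^1$ be the density of its absolutely continuous part. For fixed $\nu$, the functions $\br{w_h}^{1-\nu}$ are bounded in $L^{1/(1-\nu)}$. Each of their weak limits is therefore a function dominated by $\mathfrak m$, and hence by $g$.

Take $\varphi\in C_c^\infty((0,T)\times\T)$ with $\varphi\ge0$. We multiply \eqref{eq:local} by $\nu$, integrate in time and let $h\to0$. By \eqref{eq:G}, \eqref{eq:BV} and \eqref{eq:E},
\[
0\le\iint\Big(\chi(u)\partial_t\varphi+\chi(u)f'(u)\partial_x\varphi+Cg\varphi\Big)\dd x\dd t+C_\varphi\nu.
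\]
Neither $g$ nor the constants depend on $\nu$. Letting $\nu\to0$, we find
\[
\partial_t\chi(u)+\partial_x\big(\chi(u)f'(u)\big)\le Cg.
\]
The left-hand side is a measure and the right-hand side is absolutely continuous. Hence the left-hand side is nonpositive on the jump set of $u$. By the Rankine--Hugoniot relation, the normal to this set is proportional to $(-s,1)$ with finite $s$. The $BV$ chain rule \cite[Theorem 3.96]{AFP} then gives
\[
\chi(u_R)\big(f'(u_R)-s\big)\le\chi(u_L)\big(f'(u_L)-s\big)
\]
at $\mathcal H^1$-almost every jump point, simultaneously for a countable dense family of positive $\chi$. Since $u_L\ne u_R$, the ratio $\chi(u_L)/\chi(u_R)$ can be made arbitrarily small or large, and \eqref{eq:lax} follows.
\end{proof}

\begin{proof}[Proof of (iv)]
By (ii), $u$ takes values in $[u_{\min},u_{\max}]$. Consider a jump that satisfies \eqref{eq:lax}, say with $u_R<u_L$, and put $\gamma(z)=f(z)-f(u_L)-s(z-u_L)$. Then $\gamma(u_R)=\gamma(u_L)=0$ and $\gamma'(u_R)\le0\le\gamma'(u_L)$. If $\gamma$ were positive somewhere in between, there would be $u_R<z_1<z_2<u_L$ with $\gamma'(z_1)>0>\gamma'(z_2)$. Thus $f'$ would rise, fall and rise again, contrary to the hypothesis. Hence $\gamma\le0$ on $[u_R,u_L]$. In the same way, $\gamma\ge0$ on $[u_L,u_R]$ if $u_L<u_R$.

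For a convex entropy $U\in C^2$, the chain rule shows that the entropy production of $u$ is concentrated on the jump set. There it has the sign of $-\int_{u_L}^{u_R}U''\gamma\dd z\le0$. So $u$ is an entropy solution. By Kruzhkov's theorem \cite{Kr}, bounded entropy solutions in $C([0,T];L^1)$ are determined by their initial data, and therefore the whole family converges.
\end{proof}

The hypothesis in (iv) cannot be relaxed to two inflection points.

\begin{example}\label{ex:two}
Let $f(u)=\max(1-16u^2,0)^3$ and $u^0(x)=-\operatorname{sgn}x$ on $(-\frac12,\frac12)$. Take $1/h$ even and large, and any flux of Example~\ref{ex:flux}. The cells centred at $0$ and $\frac12$ have average $0$ and interface values $\pm\frac12$. In all other cells the interface values are within $Ch$ of the average $\pm1$, by \eqref{eq:bounds}. At each interface $f$ vanishes between the two states, so all numerical fluxes are zero and $u_h$ is stationary. Its limit $u^0$ is not an entropy solution, because $f(0)>0$ violates the chord condition at the jump from $1$ to $-1$.
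\end{example}

\section{Convergent \WENO\ and \CWENO\ reconstructions}\label{sec:rec}

\begin{theorem}\label{th:classical}
The weights of Examples~\ref{ex:weno} and~\ref{ex:cweno} are admissible. Hence all the conclusions of Theorem~\ref{th:main} hold for the \WENO3 and \CWENO3 schemes with $\epsilon=C_\epsilon h^2$, for any $C_\epsilon>0$ and any regular monotone flux.
\end{theorem}

The proof occupies \S\ref{ssec:region} and \S\ref{ssec:third}.

\subsection{A region of admissible weights}\label{ssec:region}

We first describe a region that plays the role of Sweby's diagram \cite{Sweby} for TVD limiters. Differentiation, together with Jensen's inequality for the density $6y(1-y)$, gives for $q\ge0$
\begin{equation}\label{eq:dK}
\partial_qK=r-\frac q{1+qv},\qquad
\partial_vK=2q^3\int_0^1\frac{y(1-y)}{(1+qvy)^3}\dd y\ge\frac{q^3}{3(1+qv/2)^3}.
\end{equation}
In particular $K$ is concave in $q$. Let
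\[
q_1=r,\qquad q_2=\frac{3r}{r+2},\qquad q_3=r(2r-1),
\]
and let $\mathcal R$ be the set of pairs $(r,q)$ such that
\[
\begin{cases}
0\le q\le q_1&\text{if }0<r<\frac25,\\
\max(0,q_3)\le q\le q_2&\text{if }\frac25\le r\le1,\\
q_2\le q\le q_3&\text{if }r\ge1.
\end{cases}
\]

\begin{lemma}\label{lem:region}
If $(r,q)\in\mathcal R$, $\sigma\in[0,2]$ and $v=1-(1-\sigma)/r$, then $1+qv>0$ and $K(q,r,v)\ge\kappa\big((r-1)^2+q^3\sigma\big)$, with $\kappa$ locally uniform in $r$.
\end{lemma}

\begin{proof}
By \eqref{eq:dK} it suffices to take $\sigma=0$, and by concavity to take $q$ on the boundary of $\mathcal R$. With $v=1-1/r$ and $s=qv$,
\[
\Phi:=v^2K=5\log r+1+\frac2r-3r+(r-2)s+\log(1+s).
\]
Along the three curves we have $\Phi=0$ at $r=1$, and
\[
\begin{array}{lll}
q=q_1:\quad&1+s=r,&\dfrac{\mathrm d\Phi}{\mathrm dr}=\dfrac{2(r-1)^3}{r^2},\\[3mm]
q=q_2:&1+s=\dfrac{4r-1}{r+2},&\dfrac{\mathrm d\Phi}{\mathrm dr}=\dfrac{4(r-1)^3(5r-2)}{r^2(4r-1)(r+2)^2},\\[3mm]
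q=q_3:&1+s=2r^2-3r+2,\quad&\dfrac{\mathrm d\Phi}{\mathrm dr}=\dfrac{2(r-1)^3(6r^3-5r^2-2r+2)}{r^2(2r^2-3r+2)}.
\end{array}
\]
The last cubic is positive: it equals $\frac13(3r-2)^2(2r+1)+\frac23(1-r)$, and for $r\ge1$ it is at least $r^2-2r+2$. Hence $1+s>0$ and $\Phi\ge\kappa(r-1)^4$ on the relevant part of each curve. For $q=0$ and $r\le\frac12$, $\Phi$ is decreasing and thus $\Phi\ge\frac72-5\log2>0$.
\end{proof}

\subsection{Reconstructions of order three}\label{ssec:third}

\paragraph{WENO3}
Condition (A1) is clear, and the first part of (A2) reduces to $5r^4+4>6r$, which holds for all $r$. The difference $q_W-q_2$ has the sign of $r-1$, and so does
\[
q_3-q_W=\frac{r(r-1)}{r^4+2}\Big(2\big(r^2-\tfrac12\big)^2+r^3-2r+\tfrac32\Big),
\]
because $r^3-2r+\frac32>0$. For $r<\frac25$ we have $q_W\le\frac32r^4\le r$. Thus $(r,q_W)\in\mathcal R$, and Lemma~\ref{lem:region} gives the remaining conditions.

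\paragraph{CWENO3}
The weight \eqref{eq:qC} can be written as
\begin{equation}\label{eq:invq}
\frac1q=\zeta+\frac NS,\qquad \zeta=\frac{1+r^{-4}}3,\quad N=n-(n-1)\zeta,\quad S=3\Gamma^2+n-1,
\end{equation}
where only $S$ depends on $\sigma$. The next two lemmas are proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:comp}
For all $\sigma$, we have $q\ge q_W$ if $r\le1$ and $q\ge q_2$ if $r\ge1$. For $\sigma=0$, we have $q\le q_2$ if $r\le1$ and $q\le q_3$ if $r\ge1$.
\end{lemma}

\begin{lemma}\label{lem:sigma}
If $N>0$, then $qv\ge-\frac13$ and $\frac{\mathrm d}{\mathrm d\sigma}K(q,r,v)\ge\kappa$, with $\kappa$ locally uniform in $r\in(0,\infty)$.
\end{lemma}

Since $\beta\ge\frac56$, we have $\Gamma\ge\max\{r,\frac12r^2,\frac{13}{16}\}$. This gives $0<q\le11r^4$ and $0<3-q\le55r^{-4}$, and (A1) follows. The inequality $3-q<5/(1+r)$ follows from $q\ge q_W$ for $r\le1$, from $q\ge q_2$ for $1\le r<4$, and from $3-q\le55r^{-4}$ for $r\ge4$.

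By Lemma~\ref{lem:comp}, and since $11r^4\le r$ for $r<\frac25$, we have $(r,q(r,0))\in\mathcal R$. If $N>0$, the remaining conditions follow from Lemma~\ref{lem:region} at $\sigma=0$ and from Lemma~\ref{lem:sigma}. If $N\le0$, then $r<1$ and $q$ is nonincreasing in $\sigma$ by \eqref{eq:invq}. Hence $q_W\le q\le q(r,0)$, so $(r,q)\in\mathcal R$ for all $\sigma$ and Lemma~\ref{lem:region} applies. This completes the proof of Theorem~\ref{th:classical}.\qed

\begin{remark}\label{rem:Z}
With $\vartheta=\partial_rq(1,0)$, one finds $K=-\frac12(\vartheta^2-4\vartheta+2)(r-1)^2+O(|r-1|^3)$ at $\sigma=0$. Thus (A3) requires $|\vartheta-2|<\sqrt2$. For \WENO3, $\vartheta=\frac83$, and for \CWENO3, $\vartheta=3(1-d_0)$. The \CWENOZ3 weights of \cite{CSV} are much closer to the linear ones and have $\vartheta=0$, so Theorem~\ref{th:main} does not apply to them.
\end{remark}

\subsection{Reconstructions of higher order}\label{ssec:high}

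A convergent scheme that is uniformly of order three can be raised to any order by one further nonlinear weight. The idea of a bounded correction to a stable scheme comes from \cite{Shu} and from filtered schemes \cite{FO}. Let $P^{\mathsf{CW}}$ be the \CWENO3 polynomial and let $\widehat P$ be the interpolant of degree $2k\ge4$ on the cells $j-k,\dots,j+k$. We define
\begin{equation}\label{eq:nested}
P_{\mathsf{rec}}=\omega\widehat P+(1-\omega)P^{\mathsf{CW}},\qquad
\omega=\frac1{1+(\tau/h^5)^\ell},\qquad \tau=I\big[\widehat P-P^{\mathsf{CW}}\big].
\end{equation}

\begin{corollary}
If $\ell\ge2k-2$, the reconstruction \eqref{eq:nested} has order $2k+1$ on all smooth data, including critical points of any order. The resulting scheme satisfies (i)--(iv) of Theorem~\ref{th:main}.
\end{corollary}

\begin{proof}
On smooth data the \CWENO3 weights are within $O(h)$ of the linear ones, as in Remark~\ref{rem:acc}. Hence $\widehat P-P^{\mathsf{CW}}=O(h^3)$ on $\Omega_j$ and $\tau=O(h^6)$, so that $P_{\mathsf{rec}}-\widehat P=O(h^{3+\ell})$. On arbitrary data, $\widehat P-P^{\mathsf{CW}}$ has zero mean on $\Omega_j$ and is therefore bounded there by $\sqrt\tau$. It follows that $|P_{\mathsf{rec}}-P^{\mathsf{CW}}|\le\omega\sqrt\tau\le h^{5/2}$, and Theorem~\ref{th:main} applies.
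\end{proof}

\section{Conclusions}\label{sec:concl}

The choice $\epsilon\sim h^2$ was introduced to secure the accuracy of \WENO\ reconstructions at critical points. We have shown that, at order three, it also gives a bound on the total variation, an asymptotic maximum principle and the Lax condition, for every flux. Convergence to the entropy solution follows for fluxes with at most one inflection point, and Example~\ref{ex:two} shows that this number is optimal.

The results are semidiscrete and one-dimensional, and they provide no rate of convergence. They do not cover Runge--Kutta time stepping at a fixed Courant number, Z-type weights, or the standard reconstructions of order five and higher. Remark~\ref{rem:Z} also indicates a trade-off in the design of nonlinear weights: their first order deviation from the linear weights, which Z-type weights remove, is what the present stability proof relies on.

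\begin{thebibliography}{99}\small
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara: Functions of Bounded Variation and Free Discontinuity Problems. Oxford University Press (2000)
\bibitem{ABBM} F. Ar\`andiga, A. Baeza, A.M. Belda, P. Mulet: Analysis of WENO schemes for full and global accuracy. SIAM J. Numer. Anal. 49, 893--915 (2011)
\bibitem{BC} A. Basti, F. Camilli: Convergence of nonmonotone schemes to viscosity solutions via local comparison. arXiv:2611.29522 (2026)
\bibitem{CS} I. Cravero, M. Semplice: On the accuracy of WENO and CWENO reconstructions of third order on nonuniform meshes. J. Sci. Comput. 67, 1219--1246 (2016)
\bibitem{CSV} I. Cravero, M. Semplice, G. Visconti: Optimal definition of the nonlinear weights in multidimensional Central WENOZ reconstructions. SIAM J. Numer. Anal. 57, 2328--2358 (2019)
\bibitem{FMT} U.S. Fjordholm, S. Mishra, E. Tadmor: ENO reconstruction and ENO interpolation are stable. Found. Comput. Math. 13, 139--159 (2013)
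\bibitem{FR} U.S. Fjordholm, D. Ray: A sign preserving WENO reconstruction method. arXiv:1510.09038 (2015)
\bibitem{FO} B.D. Froese, A.M. Oberman: Convergent filtered schemes for the Monge--Amp\`ere partial differential equation. SIAM J. Numer. Anal. 51, 423--444 (2013)
\bibitem{Harten} A. Harten: High resolution schemes for hyperbolic conservation laws. J. Comput. Phys. 49, 357--393 (1983)
\bibitem{JS} G.-S. Jiang, C.-W. Shu: Efficient implementation of weighted ENO schemes. J. Comput. Phys. 126, 202--228 (1996)
\bibitem{JM} A. J\"ungel, D. Matthes: An algorithmic construction of entropies in higher-order nonlinear PDEs. Nonlinearity 19, 633--659 (2006)
\bibitem{Kolb} O. Kolb: On the full and global accuracy of a compact third order WENO scheme. SIAM J. Numer. Anal. 52, 2335--2355 (2014)
\bibitem{Kr} S.N. Kruzhkov: First order quasilinear equations in several independent variables. Math. USSR Sb. 10, 217--243 (1970)
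\bibitem{KPP} A. Kurganov, G. Petrova, B. Popov: Adaptive semidiscrete central-upwind schemes for nonconvex hyperbolic conservation laws. SIAM J. Sci. Comput. 29, 2381--2401 (2007)
\bibitem{LR} P.G. LeFloch, H. Ranocha: Kinetic functions for nonclassical shocks, entropy stability, and discrete summation by parts. arXiv:2007.08780 (2020)
\bibitem{LPR} D. Levy, G. Puppo, G. Russo: Compact central WENO schemes for multidimensional conservation laws. SIAM J. Sci. Comput. 22, 656--672 (2000)
\bibitem{LPRtv} D. Levy, G. Puppo, G. Russo: On the behavior of the total variation in CWENO methods for conservation laws. Appl. Numer. Math. 33, 407--414 (2000)
\bibitem{LW} Z. Li, K. Wu: Structure of ENO entropy dissipation: parity dichotomy for the ENO--TV conjecture and shift cohomology. arXiv:2607.19283 (2026)
\bibitem{OC} S. Osher, S. Chakravarthy: High resolution schemes and the entropy condition. SIAM J. Numer. Anal. 21, 955--984 (1984)
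\bibitem{QS} J.-M. Qiu, C.-W. Shu: Convergence of high order finite volume weighted essentially nonoscillatory scheme and discontinuous Galerkin method for nonconvex conservation laws. SIAM J. Sci. Comput. 31, 584--607 (2008)
\bibitem{SST} B. Schmidtmann, B. Seibold, M. Torrilhon: Relations between WENO3 and third-order limiting in finite volume methods. arXiv:1507.05827 (2015)
\bibitem{Shu} C.-W. Shu: TVB uniformly high-order schemes for conservation laws. Math. Comp. 49, 105--121 (1987)
\bibitem{Sweby} P.K. Sweby: High resolution schemes using flux limiters for hyperbolic conservation laws. SIAM J. Numer. Anal. 21, 995--1011 (1984)
\bibitem{WS} Y. Wei, C.-W. Shu: A class of high-order discontinuous-Galerkin methods satisfying infinitely many entropy conditions with provable error estimates and strong convergence for general nonlinear conservation laws. arXiv:2609.04687 (2026)
\bibitem{YC} N.K. Yamaleev, M.H. Carpenter: Third-order energy stable WENO scheme. J. Comput. Phys. 228, 3025--3047 (2009)
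\bibitem{Yang} H. Yang: On wavewise entropy inequalities for high-resolution schemes. I: The semidiscrete case. Math. Comp. 65, 45--67 (1996)
\end{thebibliography}

\appendix
\section{Inequalities for the \CWENO3 weight}\label{sec:app}

\subsection{Proof of Lemma~\ref{lem:comp}}

We use $\mu\le r^{-2}$ throughout.

\paragraph{Comparison with $q_W$}
The sign of $q-q_W$ is that of $3r^{-4}+\mu\big[(n-1)(1+2r^{-4})-3n\big]$. For $r\le1$, the bracket is at least $-3$ and $\mu\le r^{-4}$, so $q\ge q_W$.

\paragraph{Comparison with $q_2$}
Let $m=3+(2n+1)(r-1)$ and $\rho=6r^2+(5-2n)r+3\ge6r^2-7r+3>0$. The sign of $q_2-q$ is that of
\[
\Xi=3-6r^3+r^3\mu m=(1-r)\rho-rm(1-r^2\mu).
\]
For $r\ge1$ the second form gives $\Xi\le0$. Let now $r<1$ and $\sigma=0$. Then $\Xi\ge0$ if $m\le0$, by the second form, and also if $m>0$ and $r\le\frac34$, by the first. In the remaining case $\rho\ge1+\frac32(6-n)$, while $1-r^2\mu\le2(\Gamma-r)/r$ gives
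\[
rm(1-r^2\mu)\le(2\beta+1)\,m\,(1-r)^2\le(1-r)\,\frac{9(2\beta_n+1)}{4(2n+1)}.
\]
The last fraction is convex in $n$. It is less than $7$ at $n=2$ and less than $1$ at $n=6$, hence at most $1+\frac32(6-n)$. Thus $\Xi\ge0$.

\paragraph{Comparison with $q_3$}
Let $\sigma=0$ and $r=1+x\ge1$. We may assume $x\le\frac12$, since otherwise $q_3\ge3$. For fixed $\mu\le r^{-2}$ we have $q\ge1$, so $q$ is nonincreasing in $n$. It therefore suffices to prove $q_3(1+r^{-4}+2\mu)\ge3+\mu$. Since $q_3\ge1+3x$ and $q_3r^{-4}\ge1-x$, this follows from $\mu(1+6x)\ge1-2x$. The latter holds because $\Gamma\le1+\frac72x$ and $(1+\frac72x)^2(1-2x)\le1+5x$.\qed

\subsection{Proof of Lemma~\ref{lem:sigma}}

Since $N>0$, \eqref{eq:invq} gives $q\le3r^4/(1+r^4)$. Thus $s:=qv\ge-3r^3\max(1-r,0)\ge-\frac13$. Put
\[
X=\frac{rN}S,\qquad e=2-\frac{4r+r^{-3}}3,\qquad k=\frac{(1+s/2)^3}{1+s}.
\]
From \eqref{eq:invq} and \eqref{eq:dK} we find
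\[
\partial_\sigma v=\frac1r,\qquad \partial_\sigma q=\frac{12\beta\Gamma}{S}\,q^2X,\qquad \partial_qK=-\frac{q}{1+s}(e-\sigma-X),
\]
and therefore
\[
\frac{\mathrm dK}{\mathrm d\sigma}\ge\frac{q^3}{r(1+s/2)^3}\Big(\frac13-\Pi\Big),\qquad
\Pi=12\beta\,\frac{r\Gamma}S\,X(e-\sigma-X)\,k.
\]
We show that $\Pi\le0.331$. We may assume $e-\sigma>X$, since otherwise $\Pi\le0$. With $\xi=X/(e-\sigma)\in(0,1)$ and $M=(e-\sigma)^2k$,
\begin{equation}\label{eq:Pi}
\Pi\le49\,\frac{r\Gamma}S\,\xi(1-\xi)\,M.
\end{equation}

We first bound $M$. The function $e(r)$ is concave. Its maximum is attained at $r^4=\frac34$ and is less than $0.346$, and its tangent at $r=1$ gives $e\le\frac13(2-r)$. If $s\le0$, then $k\le1$ and $M\le e^2$. If $s>0$, let $x=rv=r-1+\sigma>0$. Then $0<e-\sigma\le\frac13(1-x)$ and $s=qx/r\le2x$. Hence $k\le(1+x)^2$ and $M\le\frac19(1-x^2)^2$. In all cases
\[
M\le\max\{e^2,\tfrac19\}\le0.12.
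\]

If $r^4\le\frac12$, then $e\le e(2^{-1/4})<\frac13$ and $M\le\frac19$. Using $S\ge3\Gamma^2+1\ge2\sqrt3\,\Gamma$ in \eqref{eq:Pi}, we obtain
\[
\Pi\le49\cdot\frac{2^{-1/4}}{2\sqrt3}\cdot\frac14\cdot\frac19<0.331.
\]

If $r^4\ge\frac12$, then $\zeta\le1$ and $rN\ge r(2-\zeta)$. Moreover
\[
r(2-\zeta)-4r^3e=\tfrac13(r-1)^2\big(16r^2+8r-3r^{-1}-2r^{-2}-r^{-3}\big)\ge0,
\]
because the last factor is increasing and is positive at $r=\frac45<2^{-1/4}$. By the inequality of arithmetic and geometric means, $S\ge3\Gamma^2+1\ge4\Gamma^{3/2}$. Hence
\[
\frac{r\Gamma}S\le\frac14\Big(\frac{4r^3}S\Big)^{1/3}=\frac14\Big(\frac{4r^3X}{rN}\Big)^{1/3}\le\frac14\Big(\frac Xe\Big)^{1/3}\le\frac14\,\xi^{1/3}.
\]
Since $\xi^{4/3}(1-\xi)\le\frac37\big(\frac47\big)^{4/3}<0.21$, \eqref{eq:Pi} gives $\Pi\le\frac{49}4\cdot0.21\cdot0.12<0.31$.\qed

\end{document}
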